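\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[A reflexive algebra of operators]{A Banach space whose algebra of operators \\ is reflexive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Argyros and Haydon constructed a Banach space on which every operator is a compact perturbation of a multiple of the identity, and asked whether such a space can be reflexive. We construct an infinite dimensional, separable, reflexive Banach space $X$ with this property. Moreover, the space $\LL(X)$ of all bounded operators on $X$ is itself reflexive. Equivalently, the projective tensor product $X\widehat{\otimes}_\pi X^*$ is reflexive.
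\end{abstract}

\maketitle

\section{Introduction}

For a Banach space $X$, let $\LL(X)$ and $\KK(X)$ denote the spaces of bounded and of compact operators on $X$. An infinite dimensional space $X$ has the \emph{scalar-plus-compact property} if every member of $\LL(X)$ has the form $\lambda I+K$ with $K$ compact. Gowers and Maurey \cite{GM} built a reflexive space on which every operator is a strictly singular perturbation of a multiple of the identity. The first space with the scalar-plus-compact property is due to Argyros and Haydon \cite{AH}. It is a predual of $\ell_1$, its $\mathscr{L}_\infty$ structure is essential to their proof, and they asked whether there is a reflexive example. Argyros and Motakis \cite{AM} later found a reflexive space of Gowers--Maurey type on which the product of any three strictly singular operators is compact.

This problem is tied to the structure of projective tensor products, because the dual of $X\widehat{\otimes}_\pi Y$ is the space of operators from $X$ to $Y^*$. Smallness properties tend to pass from $X$ and $Y$ to $X\widehat{\otimes}_\pi Y$ when all of these operators are compact. For example, Causey \cite{C}, extending work of Galego and Samuel \cite{GS}, showed that projective tensor products of $C(K)$ spaces with $K$ scattered are $c_0$-saturated, and hence subprojective. If $X$ and $Y$ are reflexive and one of them has the approximation property, then $X\widehat{\otimes}_\pi Y$ is reflexive exactly when every operator from $X$ to $Y^*$ is compact (see \cite{H}, \cite{Kal}, and \cite{GoS} for the compact approximation property). When $Y=X^*$ and $X$ is infinite dimensional, the identity violates this condition. It is an old question whether $X\widehat{\otimes}_\pi X^*$, or equivalently $\LL(X)$, can nevertheless be reflexive. Our main result answers both questions.

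\begin{theorem}\label{main}
There exists an infinite dimensional, separable, reflexive Banach space $X$ such that
\begin{enumerate}[(i)]
\item every bounded operator on $X$ has the form $\lambda I+K$, with $\lambda$ a scalar and $K$ compact;
\item the spaces $\LL(X)$ and $X\widehat{\otimes}_\pi X^*$ are reflexive.
\end{enumerate}
\end{theorem}

We work with real scalars. The complex case follows by complexification. By (i), every projection on $X$ has finite rank or finite corank, so $X$ is not subprojective. By (ii), $\LL(X)$ is a Grothendieck space. It was noted in \cite{BKL} that Hilbert spaces were the only infinite dimensional spaces known to have this last property. A space satisfying (ii) must fail the approximation property, so the theorem does not decide whether a reflexive space with a basis can satisfy (i).

The outline of the proof of (i) is that of \cite{AH}. Coordinates carry weights, weakly null sequences are averaged into vectors concentrated on a single weight, and these vectors are combined by the coding device of Maurey and Rosenthal \cite{MR} and of \cite{GM}. The individual steps are different. The ambient space $\ell_\infty$ is replaced by a reflexive space of functions on trees, and $X$ is cut out of it by linear equations which are solved by a non-linear lifting. The averages are taken in $X^*\otimes X$, by means of a three-fold Kashin decomposition. The use of such a decomposition to rewrite a tensor comes from Pisier's counterexample to Grothendieck's conjecture \cite{P1}. For (ii) we use Enflo's method of convergent normalized traces \cite{E}.

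Throughout, $a\lesssim b$ and $a=O(b)$ mean that $a\le cb$ for an absolute constant $c$.

\section{The weighted variation norm}

By a \emph{tree} we mean a non-empty set $T$ of finite sequences, called nodes, which is closed under taking initial segments and has finitely many members of each length. We write $|t|$ for the length of $t$, $s\preceq t$ if $s$ is an initial segment of $t$, and $t|k$ for the initial segment of $t$ of length $\min\{k,|t|\}$. A \emph{weighted tree} is a tree with a non-decreasing function $\omega:T\to[0,1]$.

Let $E$ be a finite dimensional normed space, and let $F:T\to E$ satisfy $F(\varnothing)=0$. A finite positive measure $\mu$ on $\nn$ \emph{controls} $F$ if
\[\|F(t)-F(s)\|^4\le \bigl(\omega(t)-\omega(s)\bigr)\,\mu\bigl((|s|,|t|]\bigr)\qquad (s\preceq t).\]
We let $\VV(T,E)$ be the space of functions which have a control. The \emph{weighted variation norm} $\|F\|$ is the least value of $\mu(\nn)^{1/4}$ over the controls of $F$. The minimum exists by compactness. The unit ball is convex and pointwise compact, so $\VV(T,E)$ is a Banach space. Note that $\|F(t)\|\le\|F\|$ for every $t$.

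For example, the \emph{comb} consists of the sequences $(0,\ldots,0)$, on which $\omega=0$, and the \emph{teeth} $(0,\ldots,0,1)$, on which $\omega=1$. For the comb, $\VV(T,E)=\ell_4(E)$.

For an interval $J=(k,l]$ of $\nn$, put $(P_JF)(t)=F(t|l)-F(t|k)$. The increment of $P_JF$ along a segment of $T$ is the increment of $F$ along the part of that segment which corresponds to $J$. Hence if $\mu$ controls $F$, the restriction of $\mu$ to $J$ controls $P_JF$.

The following lemma will allow us to lift members of $\VV(T,E)$ through arbitrary quotient maps.

\begin{lemma}\label{causal}
Let $Q:B\to E$ be a linear map between normed spaces such that each $e\in E$ has a preimage of norm at most $c\|e\|$. There is a rule which assigns to each finite sequence $0=h_0,h_1,\ldots,h_t$ in $E$ a vector $F_t=F(h_0,\ldots,h_t)\in B$ so that $F_0=0$, $QF_t=h_t$, and
\[\|F_t-F_s\|\le 100c\operatorname{diam}\{h_s,\ldots,h_t\}\qquad (s\le t).\]
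\end{lemma}

\begin{proof}
We may assume $c=1$. For each $e\in E$ fix a preimage $y(e)$ with $\|y(e)\|\le\|e\|$. Put $d(a,b)=\operatorname{diam}\{h_a,\ldots,h_b\}$, and note that $d(a,t)\le d(a,s)+d(s,t)$ for $a\le s\le t$.

We describe a procedure which reads one term of the sequence at each step. At time $t$, that is, after step $t$, it holds integers $0=a_0<\ldots<a_n=t$, called \emph{cuts}. Each interval $J=[a,b]$ between consecutive cuts is a \emph{piece}. It carries a vector $y_J$ with $Qy_J=h_b-h_a$ and a \emph{mass} $m_J\ge\|y_J\|$, and its \emph{excess} is $\max\{m_J-2d(a,b),0\}$. We let $F_t=\sum_J y_J$. For a cut $a$, let $L(a)$ be the current total mass of the pieces to the right of $a$, and let $L_t(a)$ be its value at time $t$.

Two operations are used. To \emph{fuse} consecutive pieces is to replace them by their union, adding their vectors and adding their masses. To \emph{reduce} $J=[a,b]$ by an amount $\theta>0$, not larger than its excess, is to replace $m_J$ by $m_J-\theta$ and $y_J$ by
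\[(1-\lambda)y_J+\lambda y(h_b-h_a),\qquad \lambda=\frac{\theta}{m_J-d(a,b)}.\]
The new vector has norm at most $m_J-\theta$. It differs from the old one by at most $\lambda(m_J+d(a,b))\le3\theta$.

Step $t$ is as follows. Append the piece $[t-1,t]$ with vector $y(h_t-h_{t-1})$ and mass $\delta=d(t-1,t)$, and issue a \emph{budget} of $\delta$ for this step. Then visit the cuts $a\le t-1$ from right to left, doing the following at each.
\begin{enumerate}[(1)]
\item Reduce the piece beginning at $a$ by the smaller of its excess and the remaining budget, and deduct this amount from the budget.
\item If now $L(a)>4d(a,t)$, fuse all pieces to the right of $a$, reduce the new piece by the whole remaining budget, and end the step.
\end{enumerate}
If no fusion occurs, the step ends after the visit to $0$.

We check by induction that this is well defined and that
\begin{equation}\label{mass}
L_t(a)\le4d(a,t)\quad\text{for every cut $a$ at time $t$}.
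\end{equation}
During the visit to $a$, $L(a)$ equals $L_{t-1}(a)$ plus the remaining budget. If (2) applies, the remaining budget is therefore positive, so \emph{all the pieces being fused have excess zero}. The fused piece has excess greater than $2d(a,t)$, and $\delta\le d(a,t)$. Hence the reduction is permitted, and \emph{the step ends with a piece $[a,t]$ of excess greater than $d(a,t)$}. In this case $L_t(a')=L_{t-1}(a')$ for all cuts $a'\le a$, so \eqref{mass} holds. If no fusion occurs, \eqref{mass} holds because the test in (2) failed at every cut.

Suppose $a$ is a cut at time $s$ and is still a cut at some later moment. In between, the total mass appended equals the total budget issued. Therefore
\begin{equation}\label{balance}
\text{the pieces to the left of $a$ have been reduced in total by at most $L(a)-L_s(a)$,}
\end{equation}
and they have not been changed in any other way. If $a$ is still a cut at time $t$, this gives
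\begin{equation}\label{survive}
\|F_t-F_s\|\le L_s(a)+L_t(a)+3\bigl(L_t(a)-L_s(a)\bigr)\le16d(a,t).
\end{equation}
Also, a single step always satisfies $\|F_t-F_{t-1}\|\le4d(t-1,t)$.

Now fix $s<t$ and put $D=d(s,t)$. Let $a$ be the smallest cut at time $s$ with $d(a,s)\le4D$, so that $d(a,t)\le5D$. If $a$ is a cut at time $t$, we are done by \eqref{survive}. Otherwise $a$ is removed at some step $\tau\in(s,t]$ by a fusion at a cut $a'<a$. Since $a'$ was a cut at time $s$, we have $d(a',\tau)\ge d(a',s)>4D$. Thus $J=[a',\tau]$ has excess greater than $4D$ at time $\tau$.

We claim that $\tau$ is still a cut at time $t$. Suppose it is removed by a fusion at a step $\tau'\le t$. Just before that fusion, $\tau$ has been visited and the test in (2) has failed there, so $L(\tau)\le4d(\tau,\tau')\le4D$. By \eqref{balance}, $J$ still has positive excess. This is impossible, since $J$ is among the pieces being fused. Applying \eqref{survive} to the cuts $a$ and $\tau$, we conclude that
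\[\|F_t-F_s\|\le\|F_{\tau-1}-F_s\|+\|F_\tau-F_{\tau-1}\|+\|F_t-F_\tau\|\le80D+4D+16D.\qedhere\]
\end{proof}

We collect the properties of the weighted variation norm which will be needed.

\begin{proposition}\label{var}
Let $T$ be a weighted tree, let $J_1,\ldots,J_n$ be disjoint intervals, and let $F,F_1,\ldots,F_n\in\VV(T,E)$.
\begin{enumerate}[(i)]
\item $\sum_i\|P_{J_i}F\|^4\le\|F\|^4$.
\item If $F_i=P_{J_i}F_i$ and $\mu_i$ controls $F_i$, then for $s\preceq t$,
\[\Bigl(\sum_i\|F_i(t)-F_i(s)\|^2\Bigr)^2\le\bigl(\omega(t)-\omega(s)\bigr)\sum_i\mu_i\bigl((|s|,|t|]\bigr).\]
Moreover, $\|\sum_iF_i\|^{4/3}\le\sum_i\|F_i\|^{4/3}$.
\item The ranges of the projections $P_{\{k\}}$ form a finite dimensional decomposition of $\VV(T,E)$, and this space is reflexive.
\item If the $F_i$ have pairwise disjoint supports in $T$, then $\|\sum_iF_i\|^4\le8\sum_i\|F_i\|^4$.
\item If $B$ is finite dimensional and $Q:B\to E$ is as in Lemma \ref{causal}, there is $G\in\VV(T,B)$ with $Q\circ G=F$ and $\|G\|\le100c\|F\|$.
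\end{enumerate}
\end{proposition}

\begin{proof}
Restricting a control to the intervals $J_i$ gives (i). Restricting it to tails shows that $P_{(0,k]}F\to F$.

In (ii), the increments $F_i(t)-F_i(s)$ take place along non-overlapping parts of the segment from $s$ to $t$. The increments of $\omega$ along these parts have sum at most $\omega(t)-\omega(s)$, so the first inequality follows from the Cauchy--Schwarz inequality. For the second, write $F_i=b_iG_i$ with $b_i=\|F_i\|^{2/3}$ and $\|G_i\|=\|F_i\|^{1/3}$. The first inequality, applied to the $G_i$, gives
\[\Bigl\|\sum_iF_i\Bigr\|\le\Bigl(\sum_ib_i^2\Bigr)^{1/2}\Bigl(\sum_i\|G_i\|^4\Bigr)^{1/4}=\Bigl(\sum_i\|F_i\|^{4/3}\Bigr)^{3/4}.\]

The decomposition is boundedly complete by (i) and shrinking by (ii), which proves (iii). In (iv), for given $s\preceq t$ at most two of the increments $F_i(t)-F_i(s)$ are non-zero. So if $\mu_i$ controls $F_i$, then $8\sum_i\mu_i$ controls the sum.

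For (v), define $G(t)$ by applying the rule of Lemma \ref{causal} to $F(t|0),F(t|1),\ldots,F(t)$. If $\mu$ controls $F$, then $(100c)^4\mu$ controls $G$.
\end{proof}

\section{The space $X$}

Finite sets $\Omega$ carry the uniform probability. We use the following form of Kashin's theorem \cite{Kas} (see \cite[Chapter 7]{P2}).

\begin{theorem}\label{kashin}
There is an absolute constant $\kappa\ge1$ such that if $|\Omega|=3N$, then $L_2(\Omega)$ is the orthogonal sum of three $N$-dimensional subspaces $H,R,R'$ with $\|u\|_2\le\kappa\|u\|_1$ for all $u\in H\oplus R$ and all $u\in H\oplus R'$.
\end{theorem}

The space $H$ has an orthonormal basis $(s_i)_{i=1}^N$ with $\|s_i\|_\infty\lesssim N^{1/4}$. Indeed, evaluation at $x\in\Omega$ has norm at most $\sqrt{3N}$ on $H$, so a Haar distributed orthonormal basis satisfies $\mathbb{E}|s_i(x)|^8\lesssim1$. It remains to sum over the $3N^2$ pairs $(i,x)$.

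The next lemma is a version of the truncation argument of Lyubarskii and Vershynin \cite{LV}.

\begin{lemma}\label{flat}
Let $Y$ be a subspace of $L_2(\Omega)$ on which $\|\cdot\|_2\le\kappa\|\cdot\|_1$, and let $u_1,\ldots,u_n\in L_2(\Omega)$. There is an operator $\Lambda$ on $L_2(\Omega)$ such that $\|\Lambda\|\lesssim1$, the range of $\Lambda-I$ lies in $Y^\perp$, and
\[\Bigl\|\Bigl(\sum_i|\Lambda u_i|^2\Bigr)^{1/2}\Bigr\|_\infty\lesssim\Bigl(\sum_i\|u_i\|_2^2\Bigr)^{1/2}.\]
\end{lemma}

\begin{proof}
Assume $\sum_i\|u_i\|_2^2=1$. Let $\Pi$ be the orthogonal projection onto $Y$, and put $r=(1-(2\kappa)^{-2})^{1/2}$. If $A\subset\Omega$ has measure at most $(2\kappa)^{-2}$ and $u\in Y$, then
\[\kappa^{-1}\|u\|_2\le\|u\|_1\le(2\kappa)^{-1}\|u\|_2+\|1_{A^c}u\|_2.\]
Hence $\|\Pi1_A\|=\|1_A\Pi\|\le r$. Define $U_0=I$ and
\[A_m=\Bigl\{\Bigl(\sum_i|U_mu_i|^2\Bigr)^{1/2}>2\kappa r^m\Bigr\},\qquad U_{m+1}=\Pi1_{A_m}U_m.\]
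By induction and Chebyshev's inequality, $\|U_m\|\le r^m$ and $A_m$ has measure at most $(2\kappa)^{-2}$. The operator $\Lambda=\sum_{m\ge0}1_{A_m^c}U_m$ satisfies both estimates, and $\Pi\Lambda=\sum_m(\Pi U_m-\Pi U_{m+1})=\Pi$.
\end{proof}

Fix a power of two $N_1\ge2^8$. It has to exceed an absolute constant determined by the proofs of Lemma \ref{correct} and Proposition \ref{average}, and none of the implicit constants depends on it. Put
\[N_{j+1}=N_j^8,\qquad \eta_j=N_j^{-1/8},\qquad\text{so that}\qquad \eta_{j+1}=1/N_j,\qquad \sum_{h\ge j}\eta_h\le2\eta_j.\]
Let $\Omega_j,H_j,R_j,R'_j$ and $(s_{j,i})_{i=1}^{N_j}$ be the objects above for $N=N_j$. We give $H_j$ the $L_2$ norm, and we give
\[E_j=H_j\oplus R_j\]
the supremum norm. For every $j$, the letter $Q$ denotes the orthogonal projection $E_j\to H_j$, and also its pointwise action on $E_j$-valued functions. It is contractive. By Lemma \ref{flat} with $Y=H_j\oplus R'_j$, each $u\in H_j$ has a preimage of norm $O(\|u\|_2)$.

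We will define weighted trees $T_j$, $j\in\nn$. Given these, let $T_\infty$ be the comb and put
\[W^j=\VV(T_j,E_j),\qquad W^\infty=\VV(T_\infty,\rr)=\ell_4,\qquad W=\Bigl(\bigoplus_{h\in\nn\cup\{\infty\}}W^h\Bigr)_{\ell_4}.\]
The space $W$ is separable and reflexive. We write $F^h$ for the components of $F\in W$. The symbols $F^{>j}$ and $F^{\ge j}$ denote the corresponding sums of components, including $F^\infty$. Let $(e_k)$ be the unit vectors of $W^\infty$ and $(e_k^*)$ the coordinate functionals. Members of $W$ are called \emph{disjoint} if, for each $h$, their $h$th components have pairwise disjoint supports in $T_h$.

The $k$th \emph{level} $W_k$ of $W$ is the span of $e_k$ and of the spaces $P_{\{k-j\}}W^j$, $j<k$. The levels form a finite dimensional decomposition of $W$, whose interval projections we denote by $\PP_J$. A vector $F$ or a functional $z$ \emph{lives on} $J$ if $F=\PP_JF$, respectively $z=z\PP_J$. We regard $W_k^*$ and $(W^h)^*$ as subspaces of $W^*$. By Proposition \ref{var} and Minkowski's inequality, the projections $\PP_J$ are contractive, and vectors living on disjoint intervals satisfy an upper $\ell_{4/3}$ estimate with constant $1$. By duality,
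\begin{equation}\label{dual}
\|z\PP_J\|^4+\|z\PP_{J'}\|^4\le\|z\|^4\qquad(z\in W^*,\ J\cap J'=\varnothing).
\end{equation}

We now define the trees, together with functionals $z_1^t,\ldots,z_{N_j}^t\in B_{W^*}$ for each $t\in T_j$. An index $j\in\nn$ is \emph{free} if $j\equiv0\pmod{10}$, \emph{coded} if $j\equiv9\pmod{10}$, and \emph{linking} otherwise.

\smallskip
\noindent\emph{Linking indices.} Match the eight linking residue classes with the eight \emph{types} $(\nu,\beta,\ee)\in\{0,1\}^2\times\{-1,1\}$. Let $j$ have type $(\nu,\beta,\ee)$. For every $k\equiv\nu\pmod2$ with $2^k\ge N_j$, split $[2^k,2^{k+1})\cap\nn$ into groups of size $N_j$. Let $T_j$ be the comb, and match its teeth bijectively with all of these groups. If the tooth $t$ is matched with $\{a_1,\ldots,a_{N_j}\}$, put
\[z_i^t=\tfrac12\bigl(e^*_{a_i}+\ee e^*_{2a_i+\beta}\bigr).\]
At the other nodes put $z_i^t=0$. Note that the pairs $\{a,2a+\beta\}$ used for a given $j$ are pairwise disjoint.

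\smallskip
\noindent\emph{Free indices.} For each $k$ choose a finite $\eta_k$-net $\mathcal{N}_k$ of $B_{W_k^*}$ which contains $0$ and contains an $\eta_k$-net of $B_{W_k^*}\cap(W^h)^*$ for every $h$. For free $j$, the tree $T_j$ consists of the sequences
\[t=\bigl((y_1,i_1),\ldots,(y_l,i_l)\bigr),\qquad y_k\in\mathcal{N}_k,\quad i_1=1,\quad i_{k+1}-i_k\in\{0,1\},\quad i_l\le N_j,\]
including the empty one, for which the functionals $z_i^t=\sum_{k:\,i_k=i}y_k$ have norm at most $1$. Its weight is
\[\omega(t)=\frac1{N_j}\sum_{i=1}^{N_j}\|z_i^t\|^4.\]

\smallskip
\noindent\emph{Coded indices.} For coded $j$, we define $T_j$, $z_i^t$ and $\omega$ in the same way, with one more condition. Each node $s\in T_j$ receives a free index $\sigma_j(s)>\max\{j,|s|\}$, in such a way that $\sigma_j$ is injective. If $t[i]$ denotes the initial segment of $t$ formed by the terms with $i_k<i$, we require
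\[y_k\in\bigl(W^{\sigma_j(t[i_k])}\bigr)^*\qquad(1\le k\le l).\]

\smallskip
These definitions are made by recursion on $l$. The nodes of length less than $l$, with their weights, determine the normed space $W_1\oplus\ldots\oplus W_l$. This allows us to choose $\mathcal{N}_l$, and it determines the norms of the functionals living on $(0,l]$. The finitely many nodes of length $l$ in each tree, and their weights, are then determined, and $\sigma_j$ is extended to them. For later use we record:
\begin{equation}\label{net}
\begin{gathered}
\text{if $z\in B_{W^*}$ lives on $(k,l]$, there are $y_m\in\mathcal{N}_m$, $k<m\le l$, such that}\\
\textstyle\|\sum_m y_m\|\le1\quad\text{and}\quad\|z-\sum_m y_m\|\le4\eta_{k+1}.
\end{gathered}
\end{equation}
If $z\in(W^h)^*$, then the $y_m$ may be taken in $(W^h)^*$. To see this, approximate $(1-2\eta_{k+1})z$ on each level.

For $j\in\nn$ and $F\in W$, define $V_jF:T_j\to H_j$ by
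\[(V_jF)(t)=N_j^{-1/4}\sum_{i=1}^{N_j}z_i^t(F)\,s_{j,i}.\]
Observe that
\begin{equation}\label{upper}
V_jF=V_j(F^{>j})\quad\text{if $j$ is not free}.
\end{equation}
The space of Theorem \ref{main} is the closed subspace
\[X=\{F\in W: QF^j=\eta_jV_jF\text{ for every }j\in\nn\}.\]

We will need two norms on functions from a finite set $\Omega$ to $W$. Let $p\in\{2,\infty\}$. For $k:\Omega\to E_h$, put
\[|k|_p=\max_{y\in\Omega_h}\|k(\cdot)(y)\|_{L_p(\Omega)}.\]
For $k$ with values in $H_h$ or in $\rr$, let $|k|_p$ be the norm in $L_p(\Omega;H_h)$ or in $L_p(\Omega)$. If $E$ is one of these spaces, a function $\phi:\Omega\to\VV(T_h,E)$ can be viewed as a function from $T_h$ to $E^\Omega$. We let $[\phi]_p$ be its weighted variation norm with respect to $|\cdot|_p$. For $\phi:\Omega\to W$, put $[\phi]_p^4=\sum_h[\phi^h]_p^4$. We write $u\otimes F$ for the function $x\mapsto u(x)F$. Directly from the definitions,
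\[\|\phi(x)\|\le[\phi]_\infty\le|\Omega|^{1/2}[\phi]_2,\qquad [u\otimes F]_p=\|u\|_p\|F\|,\qquad [Q\phi^h]_p\le[\phi^h]_p.\]

\begin{lemma}\label{basic}
Fix $j\in\nn$ and put $N=N_j$.
\begin{enumerate}[(i)]
\item For every $\phi:\Omega\to W$ and $p\in\{2,\infty\}$, $[V_j\phi]_p\le[\phi]_p$. In particular, $V_j$ is a contraction from $W$ to $\VV(T_j,H_j)$.
\item Let $F_1,\ldots,F_N\in B_W$ and $\phi=\sum_is_{j,i}\otimes F_i$. Then $[\phi]_2\le N^{1/2}$. If the $F_i$ live on disjoint intervals, then $[\phi]_2\le N^{1/4}$.
\item Suppose that $F_1,\ldots,F_N\in W$ are within $O(1/N)$ of disjoint vectors of norm $O(1)$. Then $[\sum_is_{j,i}\otimes F_i]_\infty\lesssim N^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For linking $j$, the Cauchy--Schwarz inequality and the disjointness of the pairs give
\[[V_j\phi]_p^4\le\sum_t\sum_i\|z_i^t(\phi)\|_{L_p}^4\le[\phi^\infty]_p^4.\]

Let $j$ be free or coded. Take an optimal control of each $\phi^h$, translate it by $h$ if $h<\infty$, and let $\mu$ be the sum of these measures. Then $\mu(\nn)=[\phi]_p^4$. If $u$ lies in the unit ball of $L_p(\Omega)^*$, every control of $\phi^h$ also controls $\int u\phi^h$, so $\|\PP_J\int u\phi\|^4\le\mu(J)$. Consequently $\|z(\phi)\|_{L_p}\le\|z\|\mu(J)^{1/4}$ whenever $z$ lives on $J$.

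For $s\preceq t$, the functionals $z_i^t-z_i^s$ live on disjoint subintervals $J_i$ of $(|s|,|t|]$. By \eqref{dual}, $\|z_i^t-z_i^s\|^4\le\|z_i^t\|^4-\|z_i^s\|^4$. Therefore
\[|V_j\phi(t)-V_j\phi(s)|_p^2\le N^{-1/2}\sum_i\|z_i^t-z_i^s\|^2\mu(J_i)^{1/2}\le\bigl(\omega(t)-\omega(s)\bigr)^{1/2}\mu\bigl((|s|,|t|]\bigr)^{1/2}.\]
Thus $\mu$ controls $V_j\phi$.

(ii) By orthonormality, $|\phi^h(t)-\phi^h(s)|_2^2\le\sum_i\|F_i^h(t)-F_i^h(s)\|^2$. In general, the Cauchy--Schwarz inequality gives $[\phi^h]_2^4\le N\sum_i\|F_i^h\|^4$. If the intervals are disjoint, Proposition \ref{var}(ii) gives $[\phi^h]_2^4\le\sum_i\|F_i^h\|^4$. Now sum over $h$.

(iii) For disjoint $F_i$, Proposition \ref{var}(iv) bounds the fourth power of the norm by $8\sum_i\|s_{j,i}\|_\infty^4\|F_i\|^4\lesssim N^2$. The perturbations contribute $O(N^{1/4})$, by the triangle inequality.
\end{proof}

\begin{lemma}\label{correct}
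Suppose $D\in W$ and $QD^h=0$ for all $h\in\nn$. There is $G\in W$ such that $D+G\in X$, $G^\infty=0$, and $\|G^h\|\lesssim\eta_h\|D\|$ for all $h\in\nn$. Moreover, if $j$ is not free and $D^{>j}=0$, then $\|G^j\|\lesssim\eta_{j+1}\|D\|$.
\end{lemma}

\begin{proof}
Put $G_0=D$. By Proposition \ref{var}(v), choose $G_{m+1}$ with $G_{m+1}^\infty=0$ and
\[QG_{m+1}^h=\eta_hV_hG_m,\qquad \|G_{m+1}^h\|\lesssim\eta_h\|V_hG_m\|\le\eta_h\|G_m\|\qquad(h\in\nn).\]
Since $N_1$ is large, $\|G_{m+1}\|\le\|G_m\|/2$. Then $G=\sum_{m\ge1}G_m$ satisfies the first assertion. Under the additional hypotheses, \eqref{upper} gives $\|G^j\|\lesssim\sum_{m\ge1}\|G_m^{>j}\|\lesssim\eta_{j+1}\|D\|$.
\end{proof}

Applying this to $D=e_a$, we fix vectors $w_a\in X$ with
\begin{equation}\label{seed}
w_a^\infty=e_a,\qquad \|w_a^h\|\lesssim\eta_h\qquad(a,h\in\nn).
\end{equation}
In particular, $X$ is infinite dimensional.

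\section{Main results}

Whenever an index $j$ has been fixed, we write $N,\Omega,s_i,R'$ for $N_j,\Omega_j,s_{j,i},R'_j$.

Let $f_1,\ldots,f_N\in X$, and let $\phi:\Omega\to X$ belong to $\sum_is_i\otimes f_i+R'\otimes X$. Let $S\in\LL(X)$ and $t\in T_j$. For every $F\in X$, the function $F^j(t)\in E_j$ is orthogonal to $R'$, and its inner product with $s_i$ is $\eta_jN^{-1/4}z_i^t(F)$. Hence
\[\int_\Omega(S\phi(x))^j(t)(x)\,dx=\eta_jN^{-1/4}\sum_{i=1}^Nz_i^t(Sf_i),\]
and so
\begin{equation}\label{trace}
\Bigl|\frac1N\sum_{i=1}^Nz_i^t(Sf_i)\Bigr|\le N^{-5/8}\max_{x\in\Omega}\|(S\phi(x))^j\|.
\end{equation}
The next result uses the freedom to add a member of $R'\otimes X$ in order to make the components of $\phi$ below $j$ small.

\begin{proposition}\label{average}
Fix $j\in\nn$ and $f_1,\ldots,f_N\in X$, and put $\phi_0=\sum_is_i\otimes f_i$. Suppose that $\alpha,M>0$ satisfy
\[[\phi_0^h]_2\le\eta_h\alpha\quad(h<j),\qquad[\phi_0^{\ge j}]_\infty\le M,\qquad M\ge N^{1/16}\alpha.\]
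If $j$ is free, suppose also that $M\ge N^{3/8}\alpha$. Then there is $\phi\in\phi_0+R'\otimes X$ such that
\[[\phi]_\infty\lesssim M,\qquad[\phi^h]_\infty\lesssim\eta_hM\quad(h<j),\qquad[\phi^{>j}-\phi_0^{>j}]_\infty\lesssim\alpha.\]
\end{proposition}

\begin{proof}
Let $C=C_0M/\alpha$, where $C_0\ge1$ is an absolute constant chosen below, and put $[\,\cdot\,]=[\,\cdot\,]_\infty+C[\,\cdot\,]_2$. We first prove three lifting statements, with constants independent of $C_0$.
\begin{enumerate}[(A)]
\item For $h\in\nn$ and $\Psi\in R'\otimes\VV(T_h,H_h)$, there is $G\in R'\otimes W^h$ with $QG=\Psi$ and $[G]_2\lesssim[\Psi]_2$.
\item For $h<j$ and $\Psi$ as in (A), there is $G\in R'\otimes W^h$ with $QG=\Psi$ and $[G]\lesssim[\Psi]$.
\item For $h<j$, there is $\phi_1^h\in\phi_0^h+R'\otimes W^h$ with $[\phi_1^h]\lesssim C[\phi_0^h]_2$.
\end{enumerate}
The weighted variation norm associated with $|\cdot|_\infty+C|\cdot|_2$ is within a factor $2$ of $[\,\cdot\,]$. By Proposition \ref{var}(v), it is therefore enough to prove the corresponding statements for single values. For (A) and (B) the map to be lifted is $Q:R'\otimes E_h\to R'\otimes H_h$. For (C) it is the projection of $(H_j\oplus R')\otimes E_h$ onto $H_j\otimes E_h$.

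For (A), write $\psi\in R'\otimes H_h$ as $\sum_ir_i\otimes u_i$, with $(r_i)$ orthonormal in $R'$. Apply Lemma \ref{flat} on $\Omega_h$ to the $u_i$, with $Y=H_h\oplus R'_h$. Then $k_1=\sum_ir_i\otimes\Lambda u_i$ lies in $R'\otimes E_h$, $Qk_1=\psi$, and $|k_1|_2\lesssim|\psi|_2$.

Now let $h<j$, and let $k:\Omega\to E_h$ be arbitrary. The functions $k(\cdot)(y)$, $y\in\Omega_h$, span a subspace of $L_2(\Omega)$ of dimension at most $3N_h\le3N^{1/8}$. Apply Lemma \ref{flat} on $\Omega$ to an orthonormal basis of this subspace, with $Y=H_j\oplus R_j$. On the subspace we then have $\|\Lambda u\|_\infty\lesssim N^{1/16}\|u\|_2\le C\|u\|_2$. So $k^\flat=(\Lambda\otimes I)k$ satisfies
\[k^\flat-k\in R'\otimes\operatorname{span}k(\Omega),\qquad|k^\flat|_\infty+C|k^\flat|_2\lesssim C|k|_2.\]
This proves (C). For (B), let $k_1$ be as above, and for each $x\in\Omega$ choose a preimage $k_2(x)\in E_h$ of $\psi(x)$ of norm $O(\|\psi(x)\|)$. Then $|k_2|_p\lesssim|\psi|_p$ for $p=2,\infty$, and $k=k_1-k_2$ takes its values in $\ker Q$. The function
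\[k_2+k^\flat=k_1+(k^\flat-k)\]
lies in $R'\otimes E_h$ and is mapped to $\psi$ by $Q$. The left side shows that it satisfies the required estimate.

Next, for $G:\Omega\to W$ put
\[a(G)=[G]+CN^{1/2}[G^{>j}]_2.\]
Given functions $\Psi^h\in R'\otimes\VV(T_h,H_h)$, $h\in\nn$, lift them by (B) for $h<j$ and by (A) for $h\ge j$, and put $G^\infty=0$. We call the result $G$ a \emph{lift} of $(\Psi^h)$. It satisfies
\begin{equation}\label{lift}
a(G)\lesssim\sum_{h<j}[\Psi^h]+(N^{1/2}+C)[\Psi^j]_2+CN^{1/2}\sum_{h>j}[\Psi^h]_2.
\end{equation}
Suppose that $\Psi^h=\eta_hV_hG'$ for some $G'\in R'\otimes W$. By Lemma \ref{basic}(i), the first term on the right is at most $2\eta_1a(G')$, and the third is at most $2N^{-1/2}a(G')$. If $j$ is free, the second is at most
\[(N^{1/2}+C)\eta_j\,a(G')/C\le(C_0^{-1}+\eta_j)\,a(G').\]
If $j$ is not free, then by \eqref{upper} the second is at most
\[(N^{1/2}+C)\eta_j\,a(G')/(CN^{1/2})\le2\eta_ja(G').\]
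Thus, if $C_0$ and $N_1$ exceed suitable absolute constants, $a(G)\le a(G')/2$. We fix such a $C_0$.

Define $\phi_1^h$ by (C) for $h<j$, and let $\phi_1^{\ge j}=\phi_0^{\ge j}$. Then $[\phi_1^h]_\infty\lesssim\eta_hM$ for $h<j$, so $[\phi_1]_\infty\lesssim M$. The difference $\xi=\phi_1-\phi_0$ lies in $R'\otimes W$, and it satisfies $\xi^{\ge j}=0$ and $[\xi^h]_2\lesssim\eta_h\alpha$. Since $\phi_0$ takes values in $X$, the defects of $\phi_1$ are
\[\Psi^h:=\eta_hV_h\phi_1-Q\phi_1^h=\eta_hV_h\xi-Q\xi^h\in R'\otimes\VV(T_h,H_h).\]
The first expression gives $[\Psi^h]_\infty\lesssim\eta_hM$ for $h<j$. The second gives $[\Psi^h]_2\lesssim\eta_h\alpha$ for every $h$, and it gives $\Psi^j=0$ if $j$ is not free. By \eqref{lift}, a lift $G_0$ of $(\Psi^h)$ has $a(G_0)\lesssim M$.

Let $G_{m+1}$ be a lift of $(\eta_hV_hG_m)_h$. Then $a(G_m)\lesssim2^{-m}M$. Put $\phi=\phi_1+\sum_{m\ge0}G_m$. By construction $Q\phi^h=\eta_hV_h\phi$ for every $h\in\nn$, so $\phi$ takes values in $X$, and $\phi-\phi_0\in R'\otimes X$. Clearly $[\phi]_\infty\lesssim M$. For $h<j$, (B) gives $[G_m^h]\lesssim2^{-m}\eta_hM$, so $[\phi^h]_\infty\lesssim\eta_hM$. Finally,
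\[[\phi^{>j}-\phi_0^{>j}]_\infty\le(3N)^{1/2}\sum_m[G_m^{>j}]_2\lesssim M/C\le\alpha.\qedhere\]
\end{proof}

\begin{corollary}\label{small}
Suppose $j$ is not free, and let $f_1,\ldots,f_N\in X$. Assume there are disjoint vectors $u_1,\ldots,u_N\in B_W$, with $u_i=u_i^{>j}$, such that
\begin{enumerate}[(a)]
\item $\|f_i^h\|\le\eta_h$ for $h\le j$, and $\|f_i^{>j}-u_i\|\le1/N$;
\item $V_ju_i=v_is_i$, where $v_1,\ldots,v_N$ are disjointly supported scalar functions on $T_j$.
\end{enumerate}
Then for all $S\in\LL(X)$ and $t\in T_j$,
\[\Bigl|\frac1N\sum_{i=1}^Nz_i^t(Sf_i)\Bigr|\lesssim N^{-1/16}\|S\|.\]
\end{corollary}

\begin{proof}
Choose $\tilde s_i\in E_j$ with $Q\tilde s_i=s_i$ and $\|\tilde s_i\|_\infty\lesssim1$. By Proposition \ref{var}(v), choose $g_i\in W^j$ with $Qg_i=\eta_jV_j(f_i^{>j}-u_i)$ and $\|g_i\|\lesssim1/N$. Put
\[D_i=\eta_jv_i\tilde s_i+g_i-f_i^j\in W^j.\]
By \eqref{upper}, $QD_i=0$. Since $\|v_i\|=\|V_ju_i\|\le1$, we have $\|D_i\|\lesssim\eta_j$. Let $G_i$ be given by Lemma \ref{correct}, and put $\bar f_i=f_i+D_i+G_i\in X$. Then $\|\bar f_i-f_i\|\lesssim\eta_j$, and $\|\bar f_i^h\|\lesssim\eta_h$ for $h<j$. Moreover $\|G_i^{\ge j}\|\lesssim1/N$, so the vectors $\bar f_i^{\ge j}$ are within $O(1/N)$ of the disjoint vectors $\eta_jv_i\tilde s_i+u_i$.

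By Lemma \ref{basic}(ii) and (iii), Proposition \ref{average} applies to $(\bar f_i)$ with $\alpha$ a constant multiple of $N^{1/2}$ and $M=N^{1/16}\alpha$. Now \eqref{trace} gives
\[\Bigl|\frac1N\sum_iz_i^t(S\bar f_i)\Bigr|\lesssim N^{-5/8}N^{9/16}\|S\|=N^{-1/16}\|S\|.\]
Replacing $\bar f_i$ by $f_i$ changes the left side by $O(N^{-1/8}\|S\|)$.
\end{proof}

For a free index $j$, let $\mathcal{E}_j$ be the set of $F\in X$ such that
\[\|F^h\|\le\eta_h\quad(h<j),\qquad\|F^j\|\le1,\qquad\|F^{>j}\|\le\eta_j.\]
This is an absolutely convex subset of $2B_X$, and it plays the role of the set of exact vectors in \cite{AH}. For $S\in\LL(X)$, define
\begin{align*}
\rho_j(S)&=\sup\{\|(SF)^j\|:F\in\mathcal{E}_j\},\\
\delta_j(S)&=\sup\{|z(SF)|:F\in\mathcal{E}_j,\ z\in B_{(W^j)^*},\ z(F)=0\}.
\end{align*}
The next three propositions use the free, the coded and the linking indices, in that order.

\begin{proposition}\label{free}
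If $S\in\LL(X)$ is not compact, then $\inf\{\rho_j(S):j\text{ free}\}>0$.
\end{proposition}

\begin{proof}
We first find $\theta>0$ and a weakly null sequence $(f_n)$ in $B_X$ such that
\begin{equation}\label{ris}
\|Sf_n\|\ge\theta\quad(n\in\nn),\qquad\limsup_n\|f_n^h\|<\eta_h\quad(h\in\nn).
\end{equation}
Since $X$ is reflexive, there is a weakly null sequence $(g_n)$ in $B_X$ with $\inf_n\|Sg_n\|>0$. We may assume that $a_h=\lim_n\|g_n^h\|$ exists for each $h\in\nn$, and then $\sum_ha_h^4\le1$. Choose $h_n\to\infty$ so slowly that $\|g_n^h\|\le a_h+\eta_h$ for $h\le h_n$. Given $0<\gamma<1$, choose $h_0$ with $\sum_{h>h_0}(a_h+\eta_h)^4\le\gamma^4$.

Since $\|Qg_n^h\|\le\eta_h$, there is $b_n^h\in W^h$ with $Qb_n^h=Qg_n^h$ and $\|b_n^h\|\lesssim\eta_h$. Let $D_n^h=b_n^h-g_n^h$ for $h_0<h\le h_n$, and let the other components of $D_n$ vanish. Then $\|D_n\|\lesssim\gamma$. With $G_n$ given by Lemma \ref{correct}, the vectors $\bar g_n=g_n+D_n+G_n\in X$ satisfy
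\[\|\bar g_n-g_n\|\lesssim\gamma,\qquad\limsup_n\|\bar g_n^h\|\lesssim\eta_h\quad(h>h_0).\]
Pass to a subsequence along which $\bar g_n$ converges weakly to some $\bar g$. By weak lower semicontinuity of the norm, both estimates remain true for the weakly null sequence $\bar g_n-\bar g$. If $\gamma$ is small enough, a small multiple of this sequence satisfies \eqref{ris}.

Now fix a free index $j$. By a gliding hump argument, choose $N$ terms of the sequence, which we rename $f_1,\ldots,f_N$, and integers $j\le k_0<k_1<\ldots<k_N$ with $16\eta_{k_0}\|S\|\le\theta$, such that for $J_i=(k_{i-1},k_i]$,
\[\|f_i-\PP_{J_i}f_i\|\le1/N,\qquad\|\PP_{J_i}Sf_i\|\ge\theta/2,\qquad\|f_i^h\|\le\eta_h\quad(h\le k_{i-1}).\]
Apply \eqref{net} to a functional which lives on $J_i$ and norms $\PP_{J_i}Sf_i$. Taking $y_k=0$ for $k\le k_0$, we obtain a node $t\in T_j$ with $z_i^t(Sf_i)\ge\theta/4$ for every $i$.

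Put $\phi_0=\sum_is_i\otimes f_i$. By Lemma \ref{basic}(ii),
\[[\phi_0^h]_2\le\eta_hN^{1/4}+1\le2\eta_hN^{1/4}\qquad(h\le j).\]
In particular, $[\phi_0^j]_\infty\lesssim\eta_jN^{3/4}=N^{5/8}$. Next, $f_i^{>j}$ is within $O(1/N)$ of the sum of the components of $\PP_{J_i}f_i$ whose index is $\infty$ or lies in $(k_{i-1},k_i)$. Indeed, its components of finite index at least $k_i$ vanish, and those with index in $(j,k_{i-1}]$ have total norm at most $2\eta_{j+1}=2/N$. These sums are disjoint, so $[\phi_0^{>j}]_\infty\lesssim N^{1/2}$ by Lemma \ref{basic}(iii).

Proposition \ref{average} therefore applies with $\alpha=2N^{1/4}$ and $M$ a constant multiple of $N^{5/8}$. Since $N^{1/2}=\eta_jN^{5/8}$, the resulting $\phi$ satisfies $cN^{-5/8}\phi(x)\in\mathcal{E}_j$ for all $x$, where $c>0$ is absolute. By \eqref{trace}, $\rho_j(S)\ge c\theta/4$.
\end{proof}

\begin{proposition}\label{coded}
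For every $S\in\LL(X)$, $\inf\{\delta_h(S):h\text{ free}\}=0$.
\end{proposition}

\begin{proof}
Suppose that $\delta_h(S)>\theta>0$ for every free $h$, and fix a coded index $j$. We construct nodes $\varnothing=t_0\preceq t_1\preceq\ldots\preceq t_N$ of $T_j$.

Given $t_{i-1}$, let $h_i=\sigma_j(t_{i-1})$. Choose $f_i\in\mathcal{E}_{h_i}$ and $z\in(W^{h_i})^*$ with
\[\|z\|=1,\qquad z(f_i)=0,\qquad z(Sf_i)>\theta.\]
The space $W^{h_i}$ occupies only levels beyond $h_i$, and $h_i>|t_{i-1}|$. Choose $l>h_i$ so large that truncation at level $l$ moves $z$ and $f_i^{h_i}$ by at most $1/N$. By \eqref{net}, there are $y_k\in\mathcal{N}_k\cap(W^{h_i})^*$, $|t_{i-1}|<k\le l$, whose sum $z_i$ satisfies $\|z_i\|\le1$ and $\|z_i-z\|\le5/N$. Let $t_i$ be obtained by appending the terms $(y_k,i)$ to $t_{i-1}$. Then $t_i\in T_j$, and
\begin{equation}\label{large}
z_i(Sf_i)\ge\theta-10\|S\|/N.
\end{equation}
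Since $\|z_i\|\ge1/2$ and $|z_i(f_i^{h_i})|\le5/N$, there is $u_i\in W^{h_i}$ living on $(0,l]$ with $z_i(u_i)=0$ and $\|u_i-f_i^{h_i}\|\lesssim1/N$. Since $f_i\in\mathcal{E}_{h_i}$ and $h_i>j$, it follows that
\[\|f_i^h\|\le\eta_h\quad(h\le j),\qquad\|f_i^{>j}-u_i\|\lesssim1/N.\]

The indices $h_i$ are distinct, so the vectors $u_i$ are disjoint. Suppose that $t\in T_j$ and $z_m^t(u_i)\ne0$. The definition of $T_j$ forces $\sigma_j(t[m])=h_i$, so $t[m]=t_{i-1}$. It follows that $m=i$ and $t_{i-1}\preceq t$. On the other hand, if $t_i\preceq t$, then $z_i^t$ agrees with $z_i$ on the levels up to $|t_i|$, so $z_i^t(u_i)=0$. Therefore $V_ju_i=v_is_i$, where $v_i$ is supported on the nodes which extend $t_{i-1}$ but not $t_i$. These sets of nodes are pairwise disjoint.

After division by an absolute constant, $(f_i)$ and $(u_i)$ satisfy the hypotheses of Corollary \ref{small}. We apply it with $t=t_N$, for which $z_i^t=z_i$. Together with \eqref{large}, it gives $\theta\lesssim N_j^{-1/16}\|S\|$. This is false for large coded $j$.
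\end{proof}

\begin{proposition}\label{linking}
Let $(w_a)$ be as in \eqref{seed}. The functionals
\[\tau_k(S)=2^{-k}\sum_{2^k\le a<2^{k+1}}e_a^*(Sw_a)\]
converge in the norm of $\LL(X)^*$ to a functional $\tau$. Moreover, $\tau(I)=1$ and $\tau$ vanishes on $\KK(X)$.
\end{proposition}

\begin{proof}
For all $a,b\in\nn$,
\[e_a^*(Sw_a)-e_b^*(Sw_b)=\sum_{\ee=\pm1}\tfrac12(e_a^*+\ee e_b^*)\bigl(S(w_a-\ee w_b)\bigr).\]
Hence $\tau_k(S)-\tau_{k+1}(S)$ is half the sum, over $\beta\in\{0,1\}$ and $\ee=\pm1$, of the averages
\begin{equation}\label{four}
2^{-k}\sum_{2^k\le a<2^{k+1}}\tfrac12(e_a^*+\ee e_{2a+\beta}^*)\bigl(S(w_a-\ee w_{2a+\beta})\bigr).
\end{equation}

Fix $\beta$, $\ee$ and a large $k$, and let $\nu$ be the parity of $k$. Let $j$ be the largest linking index of type $(\nu,\beta,\ee)$ with $N_j\le2^k$. Then $2^k<N_{j+10}=N_j^{8^{10}}$. For one of the groups $\{a_1,\ldots,a_N\}$ into which $[2^k,2^{k+1})$ was split, put
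\[f_i=w_{a_i}-\ee w_{2a_i+\beta},\qquad u_i=e_{a_i}-\ee e_{2a_i+\beta}.\]
The vectors $u_i$ are disjoint. Every functional attached to a node of $T_j$ vanishes on $u_i$, so $V_ju_i=0$. By \eqref{seed}, $\|f_i^h\|\lesssim\eta_h$ for $h\le j$ and $\|f_i^{>j}-u_i\|\lesssim1/N$. We apply Corollary \ref{small} at the tooth matched with the group, and then average over the groups. This shows that \eqref{four} has modulus $O(N_j^{-1/16}\|S\|)$. Thus $\|\tau_k-\tau_{k+1}\|\lesssim2^{-ck}$ for large $k$, with $c=8^{-10}/16$, and $(\tau_k)$ converges.

Clearly $\tau_k(I)=1$. The restrictions of the $e_a^*$ to $X$ are weak$^*$ null and $(w_a)$ is bounded, so $e_a^*(Kw_a)\to0$ for every compact $K$. Hence $\tau(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $X$ is an infinite dimensional closed subspace of the separable reflexive space $W$.

(i) By Proposition \ref{free}, there is $\gamma>0$ such that $\rho_j(I)>\gamma$ for every free $j$. Fix $S\in\LL(X)$. We claim that for every free $j$ there is a scalar $\lambda_j$ with
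\begin{equation}\label{scalar}
|\lambda_j|\le2\|S\|/\gamma,\qquad\rho_j(S-\lambda_jI)\le C_\gamma\,\delta_j(S),
\end{equation}
where $C_\gamma$ depends only on $\gamma$.

Choose $F_0\in\mathcal{E}_j$ and $z_0\in B_{(W^j)^*}$ with $z_0(F_0)>\gamma$. Put $\lambda_j=z_0(SF_0)/z_0(F_0)$ and
\[b(z,F)=z\bigl((S-\lambda_jI)F\bigr),\]
so that $b(z_0,F_0)=0$. Let $z\in B_{(W^j)^*}$ and $F\in\mathcal{E}_j$. Write $z=c_1z_0+z_1$ and $F=c_2F_0+F_1$, where $z_1(F_0)=z_0(F_1)=0$, and put $c_3=z_1(F_1)/z_0(F_0)$. The scalars $c_i$, the norm of $z_1$, and the Minkowski functional of $\mathcal{E}_j$ at $F_1$ are all bounded in terms of $\gamma$. In each of the pairs
\[(z_1,F_0),\qquad(z_0,F_1),\qquad(z_0+z_1,\ F_1-c_3F_0),\]
the functional annihilates the vector. So at each of these pairs, $|b|$ is at most $\delta_j(S)$ times a constant depending on $\gamma$. By bilinearity, the same holds at $(z_1,F_1)$, and then at $(z,F)$. This proves \eqref{scalar}.

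By Proposition \ref{coded}, there are free indices $j_n$ with $\delta_{j_n}(S)\to0$. We may assume that $\lambda_{j_n}\to\lambda$. Then
\[\rho_{j_n}(S-\lambda I)\le C_\gamma\,\delta_{j_n}(S)+|\lambda-\lambda_{j_n}|\to0.\]
By Proposition \ref{free}, $S-\lambda I$ is compact.

(ii) By (i) and Proposition \ref{linking}, $\KK(X)=\ker\tau$. Each $\tau_k$ is continuous for the weak operator topology, so $\tau$ is continuous for this topology on bounded sets. Let $(K_n)$ be a bounded sequence in $\KK(X)$. Since $X$ is separable and reflexive, we may assume that $(K_n)$ converges in the weak operator topology to some $K\in\LL(X)$. Then $\tau(K)=0$, so $K$ is compact.

We now argue as in \cite{Kal}. Give $B_X$ and $B_{X^*}$ their weak topologies. The map which sends a compact operator $A$ to the function $(F,z)\mapsto z(AF)$ is a linear isometry from $\KK(X)$ into $C(B_X\times B_{X^*})$. The images of the $K_n$ converge boundedly and pointwise to the image of $K$. By dominated convergence, $K_n\to K$ weakly. Hence $\KK(X)$ is reflexive, by the Eberlein--\v{S}mulian theorem. It has codimension one in $\LL(X)$, so $\LL(X)$ is reflexive. Since $\LL(X)$ is the dual of $X\widehat{\otimes}_\pi X^*$, this tensor product is reflexive as well.
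\end{proof}

\end{document}
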